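\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\Flat}{\mathcal{F}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\res}{\mathbin{\llcorner}}

\title[Convergence of Lagrangian mean curvature flow]{Convergence of immortal Lagrangian mean curvature flows in Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E10, 53D12, 53C38}
\keywords{Lagrangian mean curvature flow, Thomas--Yau conjecture, special Lagrangian, Lagrangian angle, convex geometry.}

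\begin{document}

\begin{abstract}
We prove that a mean curvature flow of closed connected Lagrangian submanifolds of a compact Calabi--Yau manifold, if it exists for all time, converges at an explicit rate to a special Lagrangian integral current. Nothing is assumed about the Maslov class, the Lagrangian angle or the curvature. This establishes the convergence half of the Thomas--Yau conjecture in every dimension, with a possibly singular limit. The proof uses a planar convex set built from the level sets of the Lagrangian angle, whose weighted area decreases along the flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact Calabi--Yau manifold of complex dimension $n\geq 2$ with holomorphic volume form $\Omega$. On an oriented Lagrangian submanifold $L$ one has
$$
\Omega|_L=e^{i\theta}d\mu,
$$
and $L$ is special Lagrangian when the angle $\theta$ is constant. Mean curvature flow preserves the Lagrangian condition \cite{Smoczyk}. Thomas and Yau \cite{ThomasYau} conjectured that the flow of a stable Lagrangian exists for all time and converges to a special Lagrangian. Neves \cite{NevesFinite} showed that finite-time singularities occur in great generality, and Joyce \cite{Joyce} reformulated the conjecture for a flow that continues through singularities. In that formulation, the flow should converge as $t\to\infty$ to a finite sum of special Lagrangian integral currents.

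Both conjectures combine an existence statement with a convergence statement, and the second is not a formal consequence of the first. Convergence is known for certain graphs \cite{SmoczykWang}, under smallness assumptions \cite{HLi}, and under circle symmetry in dimension two \cite{LotayOliveira,LotayOliveira2}. It also follows from Simon's theorem \cite{Simon} when a subsequence converges smoothly. However, Su, Tsai and Wood \cite{SuTsaiWood} constructed flows that exist for all time and whose curvature is unbounded as $t\to\infty$. For a general zero-Maslov flow, the compactness arguments of Neves \cite{NevesZero} give subsequential limits that are finite sums of special Lagrangian currents; see also the discussion in \cite{YLi}. To our knowledge, it has remained open whether such a limit is independent of the subsequence, and whether a connected flow can split at infinite time into pieces with different phases.

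We answer both questions. For $t\geq1$, put
\begin{align}\label{rate}
\varepsilon(t):=
\begin{cases}
t^{-\frac{n}{n-2}} & \text{if }n\geq 3,\\
e^{-c\sqrt t} & \text{if }n=2.
\end{cases}
\end{align}

\begin{mainthm}
Let $F:L\times[0,\infty)\to M$ be a smooth mean curvature flow of Lagrangian immersions of a closed connected manifold, with initial volume at most $V$. Then $L$ is orientable, its Maslov class vanishes, and $Z:=\int_LF_t^*\Omega$ is nonzero. As $t\to\infty$, the Lagrangians $L_t$ converge in the flat norm, as varifolds, and in Hausdorff distance to a special Lagrangian integral cycle $L_\infty$, which is homologous to $L_0$ and has phase $\theta_\infty=\arg Z$. Moreover,
\begin{align*}
\sup_{L_t}|\theta-\theta_\infty|\leq C\varepsilon(t),\qquad \Flat(L_t-L_\infty)\leq C\sqrt t\,\varepsilon(t)
\end{align*}
for $t\geq C$, where the positive constants $C$ and $c$ depend only on $M$ and $V$.
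\end{mainthm}

Consequently, a closed connected Lagrangian develops a finite-time singularity if it is nonorientable, if its Maslov class is nonzero, or if its homology class contains no nonzero special Lagrangian cycle. The singular time is bounded in terms of $M$ and $V$ (Corollary \ref{lifespan}). For spheres in indecomposable classes of a K3 surface, the convergence is smooth (Corollary \ref{K3}). We also prove the convergence predicted by Joyce for every flow with singularities that satisfies three natural inequalities (Theorem \ref{weakthm}).

We do not prove long-time existence, and we do not relate the limit to a stability condition. The examples in \cite{SuTsaiWood} show that smooth convergence can fail. Their necks have size of order $t^{-1/(n-2)}$, and a neck of size $\lambda$ there produces a phase difference of order $\lambda^n$. This suggests that our rate for $\theta$ is optimal when $n\geq3$, although we do not verify this.

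The main idea comes from the proof of the Lagrangian Willmore conjecture by Lee and Yeon \cite{LeeYeon}. For a Lagrangian torus in $\C^2$, they integrate a primitive of $\Omega$ over the level sets of $\theta$ and observe that these actions trace a convex curve. They then combine an isoperimetric inequality with the Cauchy--Schwarz inequality on each level set to bound $\int|H|^2$ from below.

In a compact manifold $\Omega$ has no primitive, so we integrate $\Omega$ over the regions cut out by the level sets. This again produces a convex set. The isoperimetric inequality now bounds the distance $D$ from its boundary to a finite set of periods of $\Omega$. Along the flow, the convex set shrinks, and the argument of Lee and Yeon shows that its inward speed is at least a constant times $D^{2-2/n}$ times its curvature. Its area with respect to the weight $D^{-2+2/n}$ therefore decreases at a rate controlled from below by the oscillation of $\theta$. The weight is locally integrable, so the oscillation is integrable in time, and the theorem follows from this. The model for the last step is the decay of enclosed area under curve shortening \cite{GageHamilton}. Related area arguments are used in \cite{NevesZero,LotayOliveira2}, where a symmetry reduces the flow to a flow of plane curves.

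Section \ref{sec2} collects the facts we need about the Lagrangian angle and integral currents. Section \ref{sec3} introduces the action and estimates it. Section \ref{sec4} contains the planar convex geometry. The main theorem and its corollaries are proved in Section \ref{sec5}, and Section \ref{sec6} treats flows with singularities.

\section{Preliminaries}\label{sec2}

We fix $M$ and $V$. Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on these data. We write $S^1=\R/2\pi\mathbb{Z}$.

\subsection{The Lagrangian angle}
By a Calabi--Yau manifold we mean a K\"ahler manifold with a parallel holomorphic volume form $\Omega$. We normalize it so that $|\Omega(\xi)|\leq1$ for every unit simple $n$-vector $\xi$, with equality exactly when $\xi$ is Lagrangian \cite{HarveyLawson}.

For an oriented Lagrangian immersion $F:L\to M$, the angle $\theta:L\to S^1$ is defined by $F^*\Omega=e^{i\theta}d\mu$. The mean curvature vector is $H=J\nabla\theta$. The Maslov class vanishes when $\theta$ has a real-valued lift, and $L$ is almost calibrated when such a lift has oscillation less than $\pi$.

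Along the flow $\partial_tF=H$, we have $\partial_t\theta=\Delta\theta$ and $\partial_t\,d\mu=-|H|^2d\mu$; see \cite{ThomasYau}. If $L$ is closed, integration by parts gives
\begin{align}\label{evolution}
\frac{d}{dt}\int_L\varphi(\theta)\,d\mu=-\int_L(\varphi''+\varphi)(\theta)\,|H|^2\,d\mu
\end{align}
for every $\varphi\in C^\infty(S^1)$. In particular, the volume is nonincreasing.

\subsection{Integral currents}
We write $\Mass$ for the mass and $\Flat$ for the flat norm of a current in $M$. Given an oriented flow, $L_t$ denotes the integral cycle $(F_t)_\#[L]$. An integral $n$-cycle $S$ is \emph{special Lagrangian of phase $s$} if
$$
S\big(\mathrm{Re}(e^{-is}\Omega)\big)=\Mass(S).
$$
We use the following standard results. The first three are in \cite[4.2.16, 4.2.17, 4.4]{Federer}, and the last is Reshetnyak's theorem \cite[Theorems 2.38 and 2.39]{AFP}.
\begin{itemize}
\item[(G1)] There are $\epsilon_0,C_0>0$ such that every integral $(n-1)$-cycle $\Gamma$ with $\Mass(\Gamma)\leq\epsilon_0$ bounds an integral current $Q$ with $\Mass(Q)\leq C_0\Mass(\Gamma)^{n/(n-1)}$.
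\item[(G2)] A sequence of integral currents with bounded mass and boundary mass has a subsequence converging in the flat norm to an integral current. If the currents are cycles, the terms of this subsequence are eventually homologous to the limit.
\item[(G3)] An integer rectifiable current with finite mass and finite boundary mass is integral.
\item[(G4)] Let $S_i\to S$ weakly with bounded mass, and let $\Psi$ be a continuous, positively one-homogeneous function on $\Lambda^nTM$. If $\Psi$ is convex on each fiber, then $\int\Psi(\vec S)\,d\|S\|$ is lower semicontinuous along the sequence. If $\Mass(S_i)\to\Mass(S)$, then it is continuous along the sequence for every such $\Psi$, and so the associated varifolds converge.
\end{itemize}

\section{Actions along level sets}\label{sec3}

In this section, $L$ is a closed oriented immersed Lagrangian of volume at most $V$.

\subsection{The action and the associated convex set}
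For $s\in S^1$, set
\begin{align*}
E_s:=\{\sin(s-\theta)>0\}\subset L,\qquad \A(s):=\int_{E_s}e^{i\theta}\,d\mu .
\end{align*}
By Sard's theorem, for almost every $s$ the boundary of $E_s$ is the smooth hypersurface $\{\theta=s \bmod\pi\}$, which may be empty. We denote its volume by $\ell(s)$. If $\Omega$ were exact, $\A(s)$ would be the integral of a primitive over this hypersurface, so we call it the action. Define also
\begin{gather*}
B:=\left\{\int_Lg\,e^{i\theta}\,d\mu\ \middle|\ g:L\to[0,1]\text{ measurable}\right\}\subset\C,\\
\beta(s):=\int_L\sin_+(s-\theta)\,d\mu,
\end{gather*}
where $\sin_+=\max(\sin,0)$. As in \cite{LeeYeon}, support functions are parametrized by the unit normal $N(s)=-ie^{is}$. For a function $\phi$ on $S^1$, we put $\widehat\phi(s):=\phi(s)+\phi(s+\pi)$.

\begin{lemma}\label{body}
The set $B$ is a compact convex subset of $\{|z|\leq V\}$ containing $0$, and its support function is $\beta$. The function $\beta$ is $V$-Lipschitz, and
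\begin{align}\label{point}
\A(s)=e^{is}\big(\beta'(s)-i\beta(s)\big)
\end{align}
wherever $\beta$ is differentiable. For every $\phi\in C^\infty(S^1)$,
\begin{align}\label{curvature}
\int_{S^1}\beta\,(\phi''+\phi)\,ds=\int_L\widehat\phi(\theta)\,d\mu.
\end{align}
\end{lemma}

\begin{proof}
The set $B$ is the image of a weak-$*$ compact convex subset of $L^\infty(\mu)$ under a weak-$*$ continuous linear map. It clearly contains $0$ and lies in the stated disk. Since $\langle e^{i\theta},N(s)\rangle=\sin(s-\theta)$, the maximum of $\langle\,\cdot\,,N(s)\rangle$ over $B$ equals $\beta(s)$ and is attained at $\A(s)$. The Lipschitz bound follows from the definition of $\beta$.

The nonnegative function $\sigma\mapsto\beta(\sigma)-\langle\A(s),N(\sigma)\rangle$ vanishes at $\sigma=s$. If $\beta$ is differentiable there, we get $\beta'(s)=\langle\A(s),e^{is}\rangle$, which proves \eqref{point}. Finally, the distribution $(\sin_+)''+\sin_+$ is the sum of the unit point masses at $0$ and $\pi$, and this gives \eqref{curvature}.
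\end{proof}

Along a flow, we write $B_t$, $\A(s,t)$, $\beta(s,t)$ and $\ell(s,t)$. A \emph{test function on $(a,b)$} will mean a product $\phi(s,t)=\phi_1(s)\phi_2(t)$ of nonnegative functions $\phi_1\in C^\infty(S^1)$ and $\phi_2\in C_c^\infty(a,b)$.

\begin{lemma}\label{speed}
Along a smooth flow defined on $[a,b]$, the sets $B_t$ are nonincreasing. Every test function $\phi$ on $(a,b)$ satisfies
\begin{align}\label{key}
\left(\iint\phi\,\ell\,ds\,dt\right)^2\leq\left(\iint\beta\,\partial_t\phi\,ds\,dt\right)\left(\iint\beta\,(\partial_s^2\phi+\phi)\,ds\,dt\right).
\end{align}
\end{lemma}

\begin{proof}
The function
\begin{align}\label{kernel}
\varphi(\vartheta):=\int_{S^1}\phi_1(s)\sin_+(s-\vartheta)\,ds
\end{align}
is smooth and solves $\varphi''+\varphi=\widehat{\phi_1}$. Since $\int\beta\phi_1\,ds=\int_L\varphi(\theta)\,d\mu$, equation \eqref{evolution} yields
\begin{align*}
\frac{d}{dt}\int_{S^1}\beta\,\phi_1\,ds=-\int_L\widehat{\phi_1}(\theta)\,|H|^2\,d\mu\leq0.
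\end{align*}
Hence $\beta$ is nonincreasing in $t$, and so is $B_t$. Multiplying by $\phi_2$ and integrating, we find
\begin{align}\label{timeder}
\iint\beta\,\partial_t\phi\,ds\,dt=\int_a^b\!\!\int_L\widehat\phi(\theta,t)\,|H|^2\,d\mu\,dt.
\end{align}
As $|\nabla\theta|=|H|$, the coarea formula gives
\begin{align*}
\iint\phi\,\ell\,ds\,dt=\int_a^b\!\!\int_L\widehat\phi(\theta,t)\,|H|\,d\mu\,dt.
\end{align*}
Now apply the Cauchy--Schwarz inequality and use \eqref{curvature} and \eqref{timeder}.
\end{proof}

\subsection{An isoperimetric inequality modulo periods}
Consider the set of periods
\begin{align*}
\Per:=\{S(\Omega)\mid S\text{ is an integral $n$-cycle with }\Mass(S)\leq V+1\}.
\end{align*}
It contains $0$. It is finite, because the classes of integral cycles form a lattice in $H_n(M;\R)$, and a mass bound controls the pairing with each closed form. Put
\begin{align*}
D(z):=\mathrm{dist}(z,\Per),\qquad q:=2-\frac2n.
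\end{align*}

\begin{lemma}\label{isoper}
There is $c_0=c_0(M,V)>0$ such that every integral $n$-current $S$ with $\Mass(S)\leq V$ satisfies
\begin{align*}
\Mass(\partial S)^2\geq c_0\,D\big(S(\Omega)\big)^{q}.
\end{align*}
In particular, $\ell(s)^2\geq c_0D(\A(s))^q$ for almost every $s$.
\end{lemma}

\begin{proof}
Decrease $\epsilon_0$ in (G1) so that $C_0\epsilon_0^{n/(n-1)}\leq1$. If $\Mass(\partial S)\leq\epsilon_0$, let $Q$ be the filling of $\partial S$ given by (G1). Then $S-Q$ is a cycle of mass at most $V+1$, so
\begin{align*}
D\big(S(\Omega)\big)\leq|Q(\Omega)|\leq C_0\Mass(\partial S)^{2/q}.
\end{align*}
If $\Mass(\partial S)>\epsilon_0$, it is enough to note that $D(S(\Omega))\leq|S(\Omega)|\leq V$. For the last assertion, take $S=F_\#[E_s]$.
\end{proof}

\section{Convex geometry of the action}\label{sec4}

\subsection{A weighted area inequality}
A smooth convex curve with support function $\beta$ has length element $(\beta''+\beta)\,ds$ and inward speed $-\partial_t\beta$. Thus \eqref{key} is a lower bound for the rate at which area is swept out. The next lemma makes this precise without assuming that the convex sets are smooth or have interior points.

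\begin{lemma}\label{area}
Let $(B_t)_{a\leq t\leq b}$ be a nonincreasing family of nonempty compact convex subsets of $\C$, with support functions $\beta(\cdot,t)$. Define $\A$ almost everywhere by \eqref{point}. Suppose that $\ell\geq0$ is integrable on $S^1\times(a,b)$ and satisfies \eqref{key} for all test functions. Then every continuous function $W:\C\to[0,\infty]$ satisfies
\begin{align*}
\int_a^b\!\!\int_{S^1}W(\A)\,\ell^2\,ds\,dt\leq\int_{B_a\setminus B_b}W\,dA,
\end{align*}
with the convention $\infty\cdot0=0$.
\end{lemma}

\begin{proof}
By monotone convergence, we may assume that $W$ is bounded. Choose $R>0$ with $B_a\subset\{|z|\leq R\}$, so that $\beta$ is $R$-Lipschitz in $s$. Fix $a<a'<b'<b$. Let $\eta_\epsilon(s,t)$ be a product of standard mollifiers supported in $|s|,|t|\leq\epsilon$. For small $\epsilon$ and $t\in[a',b']$, set
\begin{align*}
\beta^\epsilon:=\beta*\eta_\epsilon+R\epsilon,\qquad \rho^\epsilon:=\partial_s^2\beta^\epsilon+\beta^\epsilon.
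\end{align*}

Every support function satisfies $\beta''+\beta\geq0$ as a distribution, so $\rho^\epsilon\geq R\epsilon$. Therefore $\beta^\epsilon(\cdot,t)$ is the support function of a smooth strictly convex body $B^\epsilon_t$. Its boundary is parametrized by $\A^\epsilon=e^{is}(\partial_s\beta^\epsilon-i\beta^\epsilon)$, has length element $\rho^\epsilon ds$, and moves inward with speed $-\partial_t\beta^\epsilon\geq0$. Applying \eqref{key} to the translates of $\eta_\epsilon$, we obtain
$$
(-\partial_t\beta^\epsilon)\,\rho^\epsilon\geq(\ell*\eta_\epsilon)^2 .
$$
It follows that
\begin{align*}
\int_{a'}^{b'}\!\!\int_{S^1}W(\A^\epsilon)\,(\ell*\eta_\epsilon)^2\,ds\,dt
&\leq\int_{a'}^{b'}\!\!\int_{S^1}W(\A^\epsilon)\,(-\partial_t\beta^\epsilon)\,\rho^\epsilon\,ds\,dt\\
&=\int_{B^\epsilon_{a'}\setminus B^\epsilon_{b'}}W\,dA.
\end{align*}

The Lipschitz bound gives $\beta(\cdot,b)\leq\beta^\epsilon(\cdot,t)\leq\beta(\cdot,a)+2R\epsilon$. Hence $B^\epsilon_{b'}$ contains $B_b$, and $B^\epsilon_{a'}$ lies in the closed $2R\epsilon$-neighborhood of $B_a$. The upper limit of the last integral as $\epsilon\to0$ is thus at most $\int_{B_a\setminus B_b}W\,dA$. By the Lebesgue differentiation theorem, $\A^\epsilon\to\A$ and $\ell*\eta_\epsilon\to\ell$ almost everywhere. We conclude by Fatou's lemma, and then let $a'\to a$ and $b'\to b$.
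\end{proof}

We shall take $W=D^{-q}$. Since $D(z)^{-q}\leq\sum_{p\in\Per}|z-p|^{-q}$ and $q<2$, we have
\begin{align}\label{finite}
\int_{\{|z|\leq V\}}D^{-q}\,dA\leq C.
\end{align}

\subsection{Thin sets and rates of decay}
Let $m(r):=r^{2/n}$ if $n\geq3$, and $m(r):=r\log(e+1/r)$ if $n=2$, with $m(0)=0$. The function $m$ is increasing, and $m(\lambda r)\leq\lambda m(r)$ for $\lambda\geq1$.

\begin{lemma}\label{thin}
If a measurable set $E\subset\{|z|\leq V\}$ lies within distance $r$ of a line, then
$$
\int_ED^{-q}\,dA\leq C\,m(r).
$$
\end{lemma}

\begin{proof}
By \eqref{finite}, we may assume that $0<r\leq1$. It suffices to estimate $\int_E|z-p|^{-q}\,dA$ for each $p\in\Per$. Take Euclidean coordinates centered at $p$ in which the line is horizontal. Then $E\subset[-R,R]\times I$, where $R=2V+1$ and $I$ is an interval of length $2r$. The integral over this rectangle is largest when $I=[-r,r]$, and in that case it is at most
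\begin{align*}
\int_{\{|z|\leq2r\}}|z|^{-q}\,dA+4r\int_r^Rx^{-q}\,dx.
\end{align*}
Both terms are bounded by $Cm(r)$, since $q=1$ for $n=2$ and $1<q<2$ for $n\geq3$.
\end{proof}

\begin{lemma}\label{ode}
Let $\delta:[0,\infty)\to[0,2\pi]$ be nonincreasing, and suppose that
\begin{align*}
G(t):=\int_t^\infty\delta(\tau)\,d\tau\leq K\,m(\delta(t))\qquad\text{for all }t\geq0.
\end{align*}
Then $\delta(t)\leq C\varepsilon(t)$ for $t\geq1$. Here $C$ and the constant $c$ in \eqref{rate} depend only on $K$ and $n$.
\end{lemma}

\begin{proof}
We work on the interval where $G>0$ and use that $G'=-\delta$ almost everywhere. If $n\geq3$, then $-G'\geq cG^{n/2}$, and so $G(t)\leq Ct^{-2/(n-2)}$.

If $n=2$, let $y:=1+\log\big(Km(2\pi)/G\big)\geq1$. The hypothesis implies $G\leq C\sqrt\delta$, and hence $\log(e+1/\delta)\leq Cy$. Using the hypothesis again, we get $G\leq C\delta y$. Thus $y'=\delta/G\geq c/y$, which gives $G(t)\leq Ce^{-c\sqrt t}$.

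In both cases the lemma follows from $\delta(t)\leq\frac2t\,G(t/2)$.
\end{proof}

\section{Convergence of smooth flows}\label{sec5}

Let $F:L\times[0,T)\to M$ be a smooth Lagrangian mean curvature flow, where $T\leq\infty$, the manifold $L$ is closed and connected, and the initial volume is at most $V$. For the moment, assume that $L$ is oriented. The image of $\theta(\cdot,t)$ is then a closed arc or all of $S^1$. Define
\begin{align*}
\delta(t):=\min\big\{\pi,\ \mathrm{length}\ \theta(L,t)\big\},\qquad \Lambda(t):=\int_{B_t}D^{-q}\,dA.
\end{align*}
If the Maslov class is nonzero, then $\delta\equiv\pi$. Otherwise $\theta$ lifts to a real solution of the heat equation and $\delta=\min\{\pi,\mathrm{osc}\,\theta\}$. By the maximum principle, $\delta$ is nonincreasing in either case.

We begin with the monotonicity formula on which everything else rests.

\begin{prop}\label{monotone}
For $0\leq a<b<T$, we have
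\begin{align*}
2c_0\int_a^b\delta(t)\,dt\leq\Lambda(a)-\Lambda(b).
\end{align*}
In particular, $t\,\delta(t)\leq C$ for all $t<T$.
\end{prop}

\begin{proof}
By Lemma \ref{speed}, we may apply Lemma \ref{area} with $W=D^{-q}$. By Lemma \ref{isoper}, $W(\A)\ell^2\geq c_0$ at almost every point where $\ell>0$. This includes the points where $\A\in\Per$, since $W(\A)=\infty$ there.

For fixed $t$, the set $\{s\mid\ell(s,t)>0\}$ agrees, up to a null set, with the union of $\theta(L,t)$ and its translate by $\pi$. This union has measure $2\delta(t)$, which proves the first assertion. The second follows from \eqref{finite} and the monotonicity of $\delta$.
\end{proof}

The number $Z=\int_Le^{i\theta}\,d\mu$ is independent of $t$, since $\Omega$ is closed. Suppose that $\delta(t)<\pi$. Then $L_t$ is almost calibrated, so $Z\neq0$ and $\theta_\infty:=\arg Z$ lies in the arc $\theta(L,t)$. Consequently,
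\begin{gather}
|\theta-\theta_\infty|\leq\delta(t),\label{angle}\\
0\leq\Vol(L_t)-|Z|=\int_L\big(1-\cos(\theta-\theta_\infty)\big)\,d\mu\leq\frac V2\,\delta(t)^2.\label{excess}
\end{gather}
Reversing the orientation of a Lagrangian plane changes its angle by $\pi$. Hence no two sheets of $L_t$ cancel, and $\Mass(L_t)=\Vol(L_t)$.

\begin{proof}[Proof of the main theorem]
Suppose that $L$ is nonorientable. Its orientation double cover is connected, and the deck transformation adds $\pi$ to $\theta$. So $\delta\equiv\pi$ on the cover, which contradicts Proposition \ref{monotone} with $2V$ in place of $V$. Thus $L$ is orientable. The same proposition gives $\delta(t)\leq\pi/3$ for $t\geq C$. In particular, the Maslov class vanishes and $Z\neq0$.

For every $t$, the set $B_t$ lies within distance $V\delta(t)$ of the line $\R Z$. This follows from \eqref{angle} when $\delta(t)<\pi$ and is trivial otherwise. Proposition \ref{monotone} and Lemma \ref{thin} give
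\begin{align*}
2c_0\int_t^\infty\delta(\tau)\,d\tau\leq\Lambda(t)\leq C\,m(\delta(t)).
\end{align*}
By Lemma \ref{ode}, $\delta(t)\leq C\varepsilon(t)$, and the estimate for $\theta$ follows from \eqref{angle}.

Let $t\geq C$. By the Cauchy--Schwarz inequality, \eqref{evolution} with $\varphi=1$, and \eqref{excess},
\begin{align}\label{dyadic}
\int_t^{2t}\!\!\int_L|H|\,d\mu\,d\tau\leq(tV)^{\frac12}\big(\Vol(L_t)-\Vol(L_{2t})\big)^{\frac12}\leq V\sqrt t\,\delta(t).
\end{align}
Summing over the intervals $[2^kt,2^{k+1}t]$, $k\geq0$, we obtain
\begin{align*}
\int_t^\infty\!\!\int_L|H|\,d\mu\,d\tau\leq C\sqrt t\,\varepsilon(t).
\end{align*}
The difference $L_b-L_a$ bounds the track of the flow over $[a,b]$, whose mass is at most $\int_a^b\int_L|H|\,d\mu\,dt$. Hence $L_t$ is Cauchy in the flat norm. By (G2), it converges at the stated rate to an integral cycle $L_\infty$ homologous to $L_0$.

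Lower semicontinuity of mass and \eqref{excess} give
\begin{align*}
\Mass(L_\infty)\leq\lim_{t\to\infty}\Mass(L_t)=|Z|=L_\infty\big(\mathrm{Re}(e^{-i\theta_\infty}\Omega)\big)\leq\Mass(L_\infty).
\end{align*}
Thus $L_\infty$ is special Lagrangian of phase $\theta_\infty$ and the masses converge. By (G4), the varifolds converge as well.

It remains to show that $F_t(L)$ converges to the support of $L_\infty$ in Hausdorff distance. Since the volume measures converge, it suffices to prove a uniform lower volume bound, for which we argue as in \cite{NevesZero}. Suppose that $\delta(t)\leq\pi/3$ and $x\in F_t(L)$. Let $S_r$ be the restriction of $L_t$ to the ball of radius $r$ about $x$, and put $v(r):=\Mass(S_r)>0$. Then $v/2\leq|S_r(\Omega)|\leq v$, and $\Mass(\partial S_r)\leq v'(r)$ for almost every $r$. Let
$$
v_0:=\tfrac12\min\{|p|\mid p\in\Per,\ p\neq0\}.
$$
As long as $v(r)\leq v_0$, we have $D(S_r(\Omega))=|S_r(\Omega)|$, so Lemma \ref{isoper} gives $v'\geq c\,v^{(n-1)/n}$. Therefore $v(r)\geq\min\{v_0,cr^n\}$, as required.
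\end{proof}

Proposition \ref{monotone} also applies to flows on finite intervals, and gives the following criterion for singularities.

\begin{cor}\label{lifespan}
There is $T_0=T_0(M,V)$ with the following property. If the smooth flow of a closed connected Lagrangian of volume at most $V$ exists beyond time $T_0$, then $L$ is orientable, $L_t$ is almost calibrated for $t\geq T_0$, and the homology class of $L_0$ contains a nonzero special Lagrangian cycle.
\end{cor}

\begin{proof}
The first two assertions follow from the bound $t\delta(t)\leq C$, applied to $L$ or to its orientation double cover. If no choice of $T_0$ gives the third, there are flows $L^i_t$ violating it that exist at times $t_i\to\infty$. Their periods $Z_i$ lie in the finite set $\Per\setminus\{0\}$, so we may assume that $Z_i=Z$ for all $i$. By \eqref{excess}, $\Mass(L^i_{t_i})\to|Z|$. By (G2), a subsequence converges to a cycle $S$ with $S(\Omega)=Z$ and $\Mass(S)\leq|Z|$. This cycle is nonzero and special Lagrangian. It is homologous to $L^i_0$ for large $i$ in the subsequence, which is a contradiction.
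\end{proof}

In complex dimension two, a homological assumption gives the smooth convergence asked for in \cite{ThomasYau}.

\begin{cor}\label{K3}
Let $M$ be a K3 surface with a Ricci-flat K\"ahler metric. Let $L_0\subset M$ be an embedded Lagrangian sphere that is not homologous to a sum of two nonzero special Lagrangian cycles of the same phase. Then the flow starting at $L_0$ either becomes singular in finite time or converges smoothly, up to reparametrization, to an embedded special Lagrangian sphere.
\end{cor}

\begin{proof}
Suppose that the flow exists for all time. The form $\mathrm{Re}(e^{-i\theta_\infty}\Omega)$ is the K\"ahler form of a hyperk\"ahler rotation of $J$. By King's theorem \cite{King}, an integral cycle calibrated by this form is a sum of irreducible holomorphic curves with positive multiplicities. By hypothesis, $L_\infty$ is a single such curve with multiplicity one. Its self-intersection is $-\chi(S^2)=-2$, so the adjunction formula shows that it is a smooth rational curve.

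By varifold convergence, the Gaussian density ratios of $L_t$ at a fixed small scale are at most $1+\epsilon$ for all centers and all large $t$, where $\epsilon>0$ is as small as we like. White's local regularity theorem \cite{White} then bounds the curvature and all its derivatives uniformly in time. Hence the convergence is smooth.
\end{proof}

\section{Extension to flows with singularities}\label{sec6}

In Joyce's picture, the flow may pass through singularities and break into pieces with different phases. We now show that convergence still holds in this setting.

\subsection{Weak flows}
If the approximate tangent planes of an integral cycle $L_t$ are Lagrangian, its angle is defined almost everywhere with respect to $\mu_t:=\|L_t\|$ by $\Omega(\vec L_t)=e^{i\theta}$. In the following definition, $h$ plays the role of $|H|$.

\begin{defn}
A \emph{weak flow} consists of integral $n$-cycles $(L_t)_{t\geq0}$ with Lagrangian tangent planes and a Borel function $h\geq0$ on $M\times[0,\infty)$, subject to the following conditions.
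\begin{itemize}
\item[(W1)] For all $a<b$, we have $\Flat(L_b-L_a)\leq\int_a^b\int h\,d\mu_t\,dt$.
\item[(W2)] For all $a<b$ and all $\varphi\in C^\infty(S^1)$ with $\varphi''+\varphi\geq0$,
$$
\int\varphi(\theta)\,d\mu_b+\int_a^b\!\!\int(\varphi''+\varphi)(\theta)\,h^2\,d\mu_t\,dt\leq\int\varphi(\theta)\,d\mu_a.
$$
\item[(W3)] For almost every $t$, all $g\in C^\infty(S^1)$ satisfy
$$
\Mass\big(\partial(L_t\res g(\theta))\big)\leq\int|g'(\theta)|\,h\,d\mu_t.
$$
\end{itemize}
\end{defn}

Flows with surgery fit this definition. Suppose that a family of Lagrangian integral cycles is continuous in the flat norm and has nonincreasing mass. Suppose also that, outside a locally finite set of times, it is a smooth flow of closed oriented immersions that are injective almost everywhere. With $h=|H|$, conditions (W1) and (W3) are immediate, and (W2) holds between the exceptional times by \eqref{evolution}.

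To check (W2) across these times, note that $\varphi''+\varphi\geq0$ means that $z\mapsto|z|\varphi(\arg z)$ is convex. So $\int\varphi(\theta)\,d\mu_t$ is lower semicontinuous in $t$ by (G4). The mass is nonincreasing and lower semicontinuous, hence right-continuous. By (G4) again, $\int\varphi(\theta)\,d\mu_t$ is right-continuous. It can therefore only jump downward.

From now on, we fix a weak flow with $\Mass(L_0)\leq V$. Taking $\varphi=1$ in (W2) shows that
\begin{align}\label{energy}
\Mass(L_b)+\int_a^b\!\!\int h^2\,d\mu_t\,dt\leq\Mass(L_a)\leq V.
\end{align}
Let $k_t$ be the density of the absolutely continuous part of the measure $\theta_*(h\mu_t)$ on $S^1$, which is finite for almost every $t$.

\begin{lemma}\label{slices}
For almost every $t$, there is a set $Y_t\subset S^1$ of full measure with the following property. If $I$ is an open arc with distinct endpoints $x,y\in Y_t$, then $S:=L_t\res\{\theta\in I\}$ is an integral current and
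$$
\Mass(\partial S)\leq k_t(x)+k_t(y).
$$
\end{lemma}

\begin{proof}
Let $\eta_\epsilon$ be a standard even mollifier on $S^1$. Let $Y_t$ consist of the points that are not atoms of $\theta_*\mu_t$ and at which $\eta_\epsilon*\theta_*(h\mu_t)\to k_t$. The function $g_\epsilon:=\eta_\epsilon*\chi_I$ satisfies
$$
|g_\epsilon'(s)|\leq\eta_\epsilon(s-x)+\eta_\epsilon(s-y),
$$
and $L_t\res g_\epsilon(\theta)\to S$ in mass. The bound follows from (W3) and the lower semicontinuity of mass. By (G3), $S$ is integral.
\end{proof}

\subsection{The limiting polygon}
Define $B_t$, $\beta$ and $\A$ as in Section \ref{sec3}, using $\mu_t$. Lemma \ref{body} holds with the same proof. Applying (W2) to the functions \eqref{kernel}, we see that $B_t$ is nonincreasing and that every test function satisfies
\begin{align}\label{weaktime}
\iint\beta\,\partial_t\phi\,ds\,dt\geq\iint\widehat\phi(\theta,t)\,h^2\,d\mu_t\,dt.
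\end{align}

The finite sets $B_t\cap\Per$ are nonincreasing and contain $0$, so they are constant for $t\geq t_0$. After translating time, we may assume that $t_0=0$. Let $\Pi$ be the convex hull of $B_0\cap\Per$. It is a polygon, a segment or a point, and it is contained in every $B_t$. We denote its support function by $\beta_\Pi$.

\begin{lemma}\label{polygon}
For $t\geq1$, the function $u:=\beta-\beta_\Pi$ satisfies
\begin{align*}
0\leq u(\cdot,t)\leq C\varepsilon(t),\qquad \int_{S^1}u(s,t)\,ds\leq C\varepsilon(t)^2.
\end{align*}
\end{lemma}

\begin{proof}
Set $\ell:=\sqrt{c_0}\,D(\A)^{q/2}$. Lemma \ref{slices} for the arc $(s-\pi,s)$, together with Lemma \ref{isoper}, gives $\ell(s,t)\leq k_t(s)+k_t(s+\pi)$ almost everywhere. Hence every test function satisfies
$$
\iint\phi\,\ell\,ds\,dt\leq\iint\widehat\phi(\theta,t)\,h\,d\mu_t\,dt.
$$
By the Cauchy--Schwarz inequality, \eqref{curvature} and \eqref{weaktime}, inequality \eqref{key} holds for this $\ell$. Lemma \ref{area} with $W=D^{-q}$ now yields
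\begin{align}\label{weakmono}
c_0\int_t^\infty\big|\{s\mid\A(s,\tau)\notin\Per\}\big|\,d\tau\leq\int_{B_t\setminus\Pi}D^{-q}\,dA.
\end{align}

The function $u$ is nonnegative and nonincreasing in $t$, so $\delta(t):=|\{s\mid u(s,t)>0\}|$ is nonincreasing. If $\A(s,t)\in\Per$, then $\A(s,t)\in\Pi$, and so $u(s,t)=0$. Thus the left side of \eqref{weakmono} is at least $c_0\int_t^\infty\delta$.

We claim that $u\leq V\delta$. If $\delta(t)<2\pi$, every point of $S^1$ lies within distance $\delta(t)/2$ of a zero of $u(\cdot,t)$, and the claim follows because $u$ is $2V$-Lipschitz in $s$. If $\delta(t)=2\pi$, it follows from $u\leq V$.

Hence $B_t\setminus\Pi$ lies within distance $V\delta(t)$ of $\partial\Pi$, which is contained in at most $\#\Per$ lines. By Lemma \ref{thin}, the right side of \eqref{weakmono} is at most $Cm(\delta(t))$. Lemma \ref{ode} gives $\delta(t)\leq C\varepsilon(t)$. Since $u\leq V\delta$ and $\int u\,ds\leq V\delta^2$, the lemma follows.
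\end{proof}

\subsection{Convergence of weak flows}

\begin{theorem}\label{weakthm}
Every weak flow converges in the flat norm as $t\to\infty$ to a finite sum
$$
L_\infty=L^1+\dots+L^k
$$
of special Lagrangian integral cycles with distinct phases, where the sum may be empty. Moreover, $\Mass(L_t)\to\sum_j\Mass(L^j)$ and $\Flat(L_t-L_\infty)=O\big(\sqrt t\,\varepsilon(t)\big)$.
\end{theorem}

\begin{proof}
Taking $\phi=1$ in \eqref{curvature} gives $\int\beta\,ds=2\Mass(L_t)$. By Lemma \ref{polygon},
$$
\Mass(L_t)-\Mass(L_{2t})\leq\frac12\int_{S^1}u(s,t)\,ds\leq C\varepsilon(t)^2.
$$
Using \eqref{energy}, we argue as in \eqref{dyadic} and sum over dyadic intervals to obtain
$$
\int_t^\infty\!\!\int h\,d\mu_\tau\,d\tau\leq C\sqrt t\,\varepsilon(t).
$$
By (W1) and (G2), the flow converges at the stated rate to an integral cycle $L_\infty$.

The measure $\beta_\Pi''+\beta_\Pi$ is supported on a finite set $\{s_1,\dots,s_k\}\subset S^1$. Since $\beta(\cdot,t)\to\beta_\Pi$ uniformly, \eqref{curvature} implies that
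\begin{align}\label{concentrate}
\mu_t\big(\{\theta\notin U\}\big)\to0
\end{align}
for every neighborhood $U$ of this set. Fix $\sigma>0$ so small that the arcs $[s_j-2\sigma,s_j+2\sigma]$ are disjoint and shorter than $\pi$. Choose times $t_i\to\infty$ at which Lemma \ref{slices} applies and $\int h\,d\mu_{t_i}\to0$. Then $k_{t_i}\to0$ in $L^1(S^1)$. We can therefore choose points
$$
x_{ij}\in Y_{t_i}\cap(s_j-2\sigma,s_j-\sigma),\qquad y_{ij}\in Y_{t_i}\cap(s_j+\sigma,s_j+2\sigma)
$$
such that the integral currents $S_{ij}:=L_{t_i}\res\{\theta\in(x_{ij},y_{ij})\}$ satisfy $\Mass(\partial S_{ij})\to0$.

By (G2), after passing to a subsequence, $S_{ij}$ converges to an integral cycle $L^j$ for each $j$. By \eqref{concentrate}, the mass of $L_{t_i}-\sum_jS_{ij}$ tends to zero, so $L_\infty=\sum_jL^j$. It also follows from \eqref{concentrate} that
$$
\Mass(S_{ij})-S_{ij}\big(\mathrm{Re}(e^{-is_j}\Omega)\big)=\int\big(1-\cos(\theta-s_j)\big)\,d\|S_{ij}\|\to0.
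$$
Together with the lower semicontinuity of mass, this shows that $L^j$ is special Lagrangian of phase $s_j$ and that $\Mass(S_{ij})\to\Mass(L^j)$. Hence $\Mass(L_{t_i})\to\sum_j\Mass(L^j)$. As $\Mass(L_t)$ is monotone, it has the same limit along the whole flow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP}
L. Ambrosio, N. Fusco, and D. Pallara, \textit{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{Federer}
H. Federer, \textit{Geometric Measure Theory}, Springer, 1969.

\bibitem{GageHamilton}
M. Gage and R. S. Hamilton, \textit{The heat equation shrinking convex plane curves}, J. Differential Geom. \textbf{23} (1986), 69--96.

\bibitem{HarveyLawson}
R. Harvey and H. B. Lawson, \textit{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem{Joyce}
D. Joyce, \textit{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. \textbf{2} (2015), 1--62.

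\bibitem{King}
J. R. King, \textit{The currents defined by analytic varieties}, Acta Math. \textbf{127} (1971), 185--220.

\bibitem{LeeYeon}
J. Lee and E. Yeon, \textit{The Lagrangian Willmore conjecture in $\mathbb{C}^2$}, arXiv:2611.39701 (2026).

\bibitem{HLi}
H. Li, \textit{Convergence of Lagrangian mean curvature flow in K\"ahler--Einstein manifolds}, Math. Z. \textbf{271} (2012), 313--342.

\bibitem{YLi}
Y. Li, \textit{Thomas--Yau conjecture and holomorphic curves}, arXiv:2203.01467 (2022).

\bibitem{LotayOliveira}
J. D. Lotay and G. Oliveira, \textit{Special Lagrangians, Lagrangian mean curvature flow and the Gibbons--Hawking ansatz}, J. Differential Geom. \textbf{126} (2024), 1121--1184.

\bibitem{LotayOliveira2}
J. D. Lotay and G. Oliveira, \textit{Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry}, arXiv:2305.05744 (2023).

\bibitem{NevesZero}
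A. Neves, \textit{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. \textbf{168} (2007), 449--484.

\bibitem{NevesFinite}
A. Neves, \textit{Finite time singularities for Lagrangian mean curvature flow}, Ann. of Math. (2) \textbf{177} (2013), 1029--1076.

\bibitem{Simon}
L. Simon, \textit{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. (2) \textbf{118} (1983), 525--571.

\bibitem{Smoczyk}
K. Smoczyk, \textit{A canonical way to deform a Lagrangian submanifold}, arXiv:dg-ga/9605005 (1996).

\bibitem{SmoczykWang}
K. Smoczyk and M.-T. Wang, \textit{Mean curvature flows of Lagrangian submanifolds with convex potentials}, J. Differential Geom. \textbf{62} (2002), 243--257.

\bibitem{SuTsaiWood}
W.-B. Su, C.-J. Tsai, and A. Wood, \textit{Infinite-time singularities of the Lagrangian mean curvature flow}, arXiv:2401.02228 (2024).

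\bibitem{ThomasYau}
R. P. Thomas and S.-T. Yau, \textit{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10} (2002), 1075--1113.

\bibitem{White}
B. White, \textit{A local regularity theorem for mean curvature flow}, Ann. of Math. (2) \textbf{161} (2005), 1487--1519.

\end{thebibliography}
\end{document}
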